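\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\newtheorem*{problem}{Problem}

\theoremstyle{definition}
\newtheorem{ex}[theo]{Example}

\newcommand{\F}{\widehat{F}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\cl}{\mathfrak{c}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\HF}{\operatorname{HF}}
\renewcommand{\labelenumi}{{\rm(\roman{enumi})}}

\title{Tarski's Problem for Free Profinite Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20E18; 03C60; 03C85; 03E55; 12F10}
\keywords{Free profinite groups; elementary equivalence; second-order logic; absolute Galois groups; embedding problems}

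\begin{document}

\begin{abstract}
We classify the free profinite groups, regarded as abstract groups, up to elementary equivalence: two non-abelian ones are elementarily equivalent if and only if their ranks satisfy the same sentences of second-order logic. One first-order sentence singles them out among all profinite groups, and a non-surjective elementary embedding between two of them exists if and only if there is a $1$-extendible cardinal. As an application, the continuum hypothesis is equivalent to a first-order property of the absolute Galois group of $\mathbb{C}(t)$.
\end{abstract}

\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Around 1945 Tarski asked whether first-order logic can tell two non-abelian free groups apart. The answer came some sixty years later (\cite{Sela}, \cite{KM}).

\begin{theo}[Sela, Kharlampovich, Myasnikov] \label{theo: Sela}
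All non-abelian free groups are elementarily equivalent. Moreover, the inclusion of a non-abelian free factor into a free group is an elementary embedding.
\end{theo}

In this article we ask the same question about the free profinite groups $\F_\kappa$, where the rank $\kappa$ is any cardinal. Infinite ranks are the ones that matter most in Galois theory. For an algebraically closed field $k$, the absolute Galois group of $k(t)$ is $\F_{|k|}$ (\cite{Douady}, \cite{Harbater}, \cite{Pop}), and Shafarevich conjectured that the absolute Galois group of $\mathbb{Q}^{\mathrm{ab}}$ is $\F_{\aleph_0}$.

Throughout, first-order notions refer to the underlying abstract groups. The language has no symbol for the topology. In finite rank the question is answered by the main result of \cite{JL}.

\begin{theo}[Jarden, Lubotzky] \label{theo: JL}
Two elementarily equivalent profinite groups are isomorphic if one of them is topologically finitely generated.
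\end{theo}

This leaves the following problem which, to our knowledge, was open even for the pair $\F_{\aleph_0}$, $\F_{\aleph_1}$.

\begin{problem}
Which free profinite groups of infinite rank are elementarily equivalent? Are there non-surjective elementary embeddings between them?
\end{problem}

The proof of Theorem \ref{theo: JL} rests on the work of Nikolov and Segal \cite{NS}, which provides definable open verbal subgroups. In infinite rank there is no such supply: a proper verbal subgroup is never open, and there are subgroups of finite index that are not open. The other established approach, due to Cherlin, van den Dries and Macintyre, replaces a profinite group by the many-sorted system of its finite quotients (\cite{CDM}, \cite{Chatzidakis}). In that language all free profinite groups of infinite rank have the same theory. Together with Theorem \ref{theo: Sela}, this suggests that the rank should also be invisible in the language of groups. We will see that it is not.

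\subsection*{Elementary equivalence}

Write $\kappa\equiv_2\lambda$ if sets of cardinality $\kappa$ and $\lambda$, with no further structure, satisfy the same second-order sentences.

\begin{theo}[Theorem \ref{theo: equivalence}] \label{theo: intro equivalence}
Let $\kappa,\lambda\geq 2$ be cardinals. Then $\F_\kappa$ and $\F_\lambda$ are elementarily equivalent if and only if $\kappa\equiv_2\lambda$.
\end{theo}

For instance, $\F_{\aleph_0},\F_{\aleph_1},\F_{\aleph_2},\ldots$ are pairwise inequivalent. On the other hand, there are free profinite groups of different ranks that are elementarily equivalent (Example \ref{ex: equivalent}). We deduce one implication of Theorem \ref{theo: intro equivalence} from a stronger statement, which compares $\F_\kappa$ with all profinite groups.

\begin{theo}[Theorem \ref{theo: axiom}] \label{theo: intro axiom}
For every second-order sentence $\varphi$ in the language of equality there is a first-order sentence $\varphi^*$ in the language of groups such that a profinite group satisfies $\varphi^*$ if and only if it is free of some rank $\kappa\geq2$ that satisfies $\varphi$.
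\end{theo}

In the terminology of Nies, Segal and Tent \cite{NST}, the group $\F_\kappa$ is therefore finitely axiomatizable among profinite groups whenever $\kappa\geq 2$ can be characterized by a second-order sentence. This applies to the finite cardinals and to $\aleph_n$, $\aleph_\omega$ and $2^{\aleph_0}$. In Galois theory we obtain:

\begin{cor}[Corollary \ref{cor: Galois}]
The absolute Galois groups of $\mathbb{C}(t)$ and $\overline{\mathbb{Q}}(t)$ are not elementarily equivalent. There is a first-order sentence that holds in the absolute Galois group of $\mathbb{C}(t)$ if and only if the continuum hypothesis is true.
\end{cor}

The closest analogs of Theorem \ref{theo: intro equivalence} known to us concern the endomorphism semigroups of free algebras (Shelah \cite{Shelah}) and the automorphism groups of abstract free groups of infinite rank (Tolstykh \cite{Tolstykh}). There, second-order logic is encoded by maps of the free object to itself. Here it is encoded by the elements of the free object.

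\subsection*{Elementary embeddings}

The profinite version of the second half of Theorem \ref{theo: Sela} turns out to be a question about large cardinals. Recall that a cardinal $\delta$ is \emph{$1$-extendible} if there is an elementary embedding $V_{\delta+1}\to V_{\zeta}$ with critical point $\delta$, for some ordinal $\zeta$ (\cite[\S 23]{Kanamori}).

\begin{theo}[Theorem \ref{theo: embeddings}] \label{theo: intro embeddings}
Let $\kappa\geq 2$.
\begin{enumerate}
\item Every continuous elementary embedding of $\F_\kappa$ into a profinite group is surjective.
\item If $\F_\kappa$ has a non-surjective elementary embedding into a profinite group, then there is a $1$-extendible cardinal $\delta\leq\kappa$.
\item If $\kappa$ is $1$-extendible, then $\F_\kappa$ has a non-surjective elementary embedding into $\F_\lambda$ for some $\lambda>\kappa$.
\end{enumerate}
\end{theo}

\medskip

The article is organized as follows. In Section 2 we study the profinite groups that solve all embedding problems of the form $A_5\wr G\twoheadrightarrow G$. A Frattini argument shows that in such a group one fixed positive formula defines all clopen subsets, and this allows us to axiomatize the class by a single sentence. In Section 3 we show that arbitrary relations between clopen subsets can be encoded by boundedly many group elements. The three theorems above are proved in Section 4. Our method uses the group $A_5$ and gives no information about free pro-$p$ groups or free prosolvable groups.

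\section{Defining the topology}

In this section we recover the topology of a non-abelian free profinite group from its group law (Theorem \ref{theo: clopen}). We begin by fixing our conventions.

\subsection{Preliminaries and notation}

We write $x^g=g^{-1}xg$ and $[x,y]=x^{-1}y^{-1}xy$. The normalizer of a subgroup $K$ of $\Gamma$ is denoted by $N_\Gamma(K)$. The \emph{core} of $K$ is the intersection of its conjugates. For a profinite group $\Gamma$, we let $\B(\Gamma)$ denote the set of its clopen subsets. Every clopen subset is a union of cosets of some open normal subgroup.

Our reference for profinite groups is \cite{RZ}. An element $x$ of a profinite group is a \emph{$p$-element} if the closed subgroup $\overline{\langle x\rangle}$ is a pro-$p$ group. The $p$-elements form a closed set. Every $x$ has a unique factorization $x=x_px'$ in $\overline{\langle x\rangle}$, where $x_p$ is a $p$-element and $x'$ has (supernatural) order prime to $p$. We call $x_p$ the \emph{$p$-part} of $x$. It is preserved by continuous homomorphisms. An element of order prime to $p$ is a $p$-th power. The Sylow theorems hold for profinite groups (\cite[Section 2.3]{RZ}).

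A subset $X$ of $\Gamma\smallsetminus\{1\}$ is a \emph{basis} of $\Gamma$ if
\begin{itemize}
\item every open normal subgroup contains all but finitely many elements of $X$,
\item no proper open subgroup contains $X$, and
\item every map from $X$ to a finite group that sends all but finitely many elements to $1$ extends to a continuous homomorphism on $\Gamma$.
\end{itemize}
In this case $X$ is discrete and $X\cup\{1\}$ is closed. All bases of $\Gamma$ have the same cardinality, and $\F_\kappa$ is the profinite group with a basis of cardinality $\kappa$. For finite $d$, an open subgroup of index $n$ in $\F_d$ is free of rank $n(d-1)+1$ (\cite[Theorem 3.6.2]{RZ}).

Second-order logic always has the full semantics, so relation variables range over all relations. We will need the following facts about $A_5$.

\begin{lemma} \label{lemma: A5}
In the alternating group $A_5$ the following statements hold.
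\begin{enumerate}
\item An element of order $2$ is not a square and an element of order $3$ is not a cube.
\item An element of order $3$ and an element of order $5$ always generate $A_5$. In particular, they do not commute.
\item Every Sylow $2$-subgroup is normalized by an element of order $3$.
\item For every $w\neq 1$ there are $g,h$ such that $[[w,g],h]$ has order $2$.
\end{enumerate}
\end{lemma}
\begin{proof}
The orders of the elements are $1,2,3,5$, there are no subgroups of order $15$ or $30$, and the normalizer of a Sylow $2$-subgroup is a point stabilizer $A_4$. This gives (i), (ii) and (iii).

The group $A_4$ has trivial center and its commutator subgroup has exponent $2$. So for every $v\neq 1$ in $A_4$ there is an $h\in A_4$ such that $[v,h]$ has order $2$. If $w$ fixes a point, we obtain (iv) by applying this twice. Otherwise we may assume that $w=(1\,2\,3\,4\,5)$. For $g=(1\,2\,3)$, the element $[w,g]=(g^{-1})^wg$ is a product of two $3$-cycles whose supports have exactly two points in common. It is therefore non-trivial and fixes a point, and we apply the observation once.
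\end{proof}

\subsection{Coordinate subgroups}

\begin{defi}
Let $\Gamma$ be a profinite group. An open subgroup $K$ of $\Gamma$ is a \emph{coordinate subgroup} if $N_\Gamma(K)$ is normal in $\Gamma$ and $N_\Gamma(K)/K\simeq A_5$. We call $\Gamma$ \emph{wreathed} if every open normal subgroup of $\Gamma$ is the normalizer of a coordinate subgroup.
\end{defi}

The terminology comes from embedding problems. If the projection $\Gamma\twoheadrightarrow G=\Gamma/N$ lifts to an epimorphism onto the regular wreath product $A_5\wr G$, then $N$ maps onto $A_5^G$, and the kernel of any one coordinate $N\to A_5$ is a coordinate subgroup with normalizer $N$. Note that a wreathed group is infinite and non-abelian.

Let $K$ be a coordinate subgroup with normalizer $N$, core $M$ and conjugacy class $\cl$. All members of $\cl$ have normalizer $N$ and core $M$, and $\Gamma/N$ acts simply transitively on $\cl$. For $u\in N$ we set
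\[
\supp(u)=\{K'\in\cl\mid u\notin K'\}.
\]
This set only depends on $u$ modulo $M$, and $\supp(u^g)=\supp(u)^g$ for $g\in\Gamma$.

\begin{lemma} \label{lemma: coordinates}
With the above notation the following statements hold.
\begin{enumerate}
\item The map $N/M\to\prod_{K'\in\cl}N/K'$ is an isomorphism.
\item If $L$ is a normal subgroup of $\Gamma$ with $L\nsubseteq M$, then $N\subseteq LM$. In particular, $M$ determines $N$ and $\cl$.
\item Let $p$ be a prime and let $u\in N$ be such that $|\supp(u)|$ is prime to $p$. If $u$ is a $p$-th power in $\Gamma/M$, then $u$ is a $p$-th power in $N/K'$ for every $K'\in\cl$.
\end{enumerate}
\end{lemma}
\begin{proof}
Statement (i) holds because the members of $\cl$ are distinct normal subgroups of $N$ with non-abelian simple quotients.

Since $\Gamma$ permutes the simple factors transitively, $N/M$ is a minimal normal subgroup of $\Gamma/M$. So if $N\nsubseteq LM$, then $LM\cap N=M$ and hence $[L,N]\subseteq M$. It follows that $L$ normalizes $K$. Thus $L\subseteq LM\cap N=M$. This proves the first claim of (ii). Consequently $N/M$ is the only minimal normal subgroup of $\Gamma/M$, and $\cl$ is the set of maximal normal subgroups of $N$ that contain $M$.

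For (iii), let $v^p\equiv u$ modulo $M$. Then $v$ commutes with $u$ modulo $M$ and so permutes $\supp(u)$. If $v\notin N$, its image in $\Gamma/N$ has order $p$ and acts freely on $\cl$, so that $p$ divides $|\supp(u)|$. Therefore $v\in N$.
\end{proof}

The next lemma says that different conjugacy classes impose independent conditions, provided that they are taken in the right order.

\begin{lemma} \label{lemma: independence}
Let $\cl_1,\ldots,\cl_r$ be distinct conjugacy classes of coordinate subgroups of $\Gamma$, with normalizers $N_i$ and cores $M_i$. Assume that $[\Gamma:M_i]\leq[\Gamma:M_r]$ for all $i$ and set $L=\bigcap_{i<r}M_i$. Then $N_r\subseteq LM_r$.
\end{lemma}
\begin{proof}
Let $i<r$. By Lemma \ref{lemma: coordinates}(ii) we have $M_i\neq M_r$, and so $M_i\nsubseteq M_r$ by the assumption on the indices. By the same lemma, the image of $M_i$ in $\Gamma/M_r$ contains $N_r/M_r$. If two normal subgroups $L_1,L_2$ of $\Gamma$ have this property, then so does $L_1\cap L_2\supseteq[L_1,L_2]$, because $N_r/M_r$ is perfect.
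\end{proof}

\begin{prop} \label{prop: free is wreathed}
For every cardinal $\kappa\geq2$, the group $\F_\kappa$ is wreathed.
\end{prop}
\begin{proof}
Let $N$ be an open normal subgroup of index $n$. As $N$ contains all but finitely many elements of a basis, it is the preimage of an open normal subgroup of a free quotient of finite rank $d\geq 2$. Preimages of coordinate subgroups are coordinate subgroups, so we may assume that $\kappa=d$. We have to find an epimorphism $\phi\colon N\twoheadrightarrow A_5$ whose kernel is not normalized by any element outside $N$. If $n=1$ any epimorphism will do. So let $n\geq 2$. Then $N$ is free of rank $r=n(d-1)+1\geq n+1\geq 3$.

By Lemma \ref{lemma: A5}(ii), the group $A_5$ has at least $20\cdot 24=480$ generating pairs. So there are at least $480\cdot 60^{r-2}$ epimorphisms $\phi$.

Suppose that $\ker(\phi)$ is normalized by some $g\notin N$. The group $U=\langle g\rangle N$ is free of rank $(r-1)/[U:N]+1\leq (r+1)/2$. Its action on $N/\ker(\phi)$ defines a homomorphism $U\to\Aut(A_5)\simeq S_5$. The restriction of this homomorphism to $N$ is $\phi$ followed by the inclusion $A_5\hookrightarrow\Aut(A_5)$, so it determines $\phi$. There are at most $n-1\leq r-2$ possibilities for $U$. Hence at most $(r-2)\,120^{(r+1)/2}$ epimorphisms have to be discarded. It remains to note that
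\[
(r-2)\,120^{(r+1)/2}<480\cdot 60^{r-2}.
\]
Indeed, for $r=3$ this reads $14400<28800$. Increasing $r$ by one multiplies the left side by at most $2\sqrt{120}<60$ and the right side by $60$.
\end{proof}

\subsection{A formula for the clopen subsets}

We first express membership in a clopen set through membership in an open normal subgroup.

\begin{lemma} \label{lemma: commutator code}
Let $K$ be a coordinate subgroup of $\Gamma$ with normalizer $N$ and core $M$, and let $X\subseteq\Gamma$ be a union of cosets of $N$. Then there are $c,d\in N$ such that
\[
\supp([c^x,d])=\begin{cases}\emptyset & \text{if } x\in X,\\ \{K^x\} & \text{if } x\notin X.\end{cases}
\]
In particular, $X=\{x\in\Gamma\mid [c^x,d]\in M\}$.
\end{lemma}
\begin{proof}
The conjugates $K^x$ correspond bijectively to the cosets $Nx$. By Lemma \ref{lemma: coordinates}(i) we can choose $c$ with $\supp(c)=\{K\}$ and of order $3$ in $N/K$. Similarly, we choose $d$ trivial in $N/K^x$ for $x\in X$ and of order $5$ in $N/K^x$ for $x\notin X$. The element $c^x$ has support $\{K^x\}$ and order $3$ in $N/K^x$. Now apply Lemma \ref{lemma: A5}(ii).
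\end{proof}

The following lemma is the key step. For an element $z$ of a group $\Gamma$, let
\[
Z_z=\{a^kb^2\mid a,b,k\in\Gamma \text{ and } [a,z] \text{ is a cube in }\Gamma\}.
\]

\begin{lemma} \label{lemma: Frattini}
Let $\Gamma$ be wreathed and let $M$ be an open normal subgroup of $\Gamma$. Then there is a $z\in\Gamma$ such that $M\subseteq Z_z$ and every element of $Z_z$ is a square in $\Gamma/M$.
\end{lemma}
\begin{proof}
Choose a coordinate subgroup $K_1$ with normalizer $M$ and let $M_1$ be its core. In this proof supports refer to the conjugacy class of $K_1$. Let $D$ be a Sylow $2$-subgroup of $M$. Its image in $M/M_1$ is a product of Sylow $2$-subgroups of the simple factors. By Lemma \ref{lemma: A5}(iii) there is a $z_0\in M$ that normalizes $DM_1$, has support $\{K_1\}$ and has order $3$ in $M/K_1$. Both $D$ and $D^{z_0}$ are Sylow $2$-subgroups of $DM_1$, so they are conjugate under $M_1$. We can therefore find a $z\in z_0M_1$ that normalizes $D$.

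Let $Y$ be the set of all $a\in\Gamma$ such that $[a,z]$ is a cube. We claim that
\[
D\subseteq Y\subseteq M.
\]
If $a\in D$, then $[a,z]=a^{-1}a^z$ lies in $D$. So it is a $2$-element and hence a cube. If $a\notin M$, then $K_1^a\neq K_1$. So $[a,z]=(z^{-1})^az$ has support $\{K_1^a,K_1\}$ and has order $3$ in $M/K_1$. By Lemmas \ref{lemma: coordinates}(iii) and \ref{lemma: A5}(i) it is not a cube. This proves the claim.

Since $Y\subseteq M$, every element of $Z_z$ is a square modulo $M$. Now let $u\in M$ and write $u=u_2u'$ with $u'$ of odd order. Then $u'$ is a square and the $2$-element $u_2\in M$ is conjugate to an element of $D\subseteq Y$. Thus $u\in Z_z$.
\end{proof}

For a triple $t=(c,d,z)$ of elements of a group $\Gamma$, let $X_t$ be the set of all $x\in\Gamma$ that satisfy
\begin{equation} \label{eqn: formula}
\forall g,h\ \exists a,b,k,s\ \bigl(\,[[[c^x,d],g],h]=a^kb^2\ \wedge\ [a,z]=s^3\,\bigr).
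\end{equation}

\begin{theo} \label{theo: clopen}
Let $\Gamma$ be a profinite group. Then $X_t$ is closed for every $t\in\Gamma^3$. If $\Gamma$ is wreathed, every clopen subset of $\Gamma$ is of the form $X_t$.
\end{theo}
\begin{proof}
Equations define closed sets. Closedness is preserved by intersections and, since $\Gamma$ is compact, by projections. So $X_t$ is closed.

Assume that $\Gamma$ is wreathed and let $X$ be clopen. Choose an open normal subgroup $N$ such that $X$ is a union of cosets of $N$, and a coordinate subgroup $K$ with normalizer $N$ and core $M$. Let $c,d$ be as in Lemma \ref{lemma: commutator code} and let $z$ be as in Lemma \ref{lemma: Frattini}. Formula (\ref{eqn: formula}) says that $[[[c^x,d],g],h]\in Z_z$ for all $g,h$.

If $x\in X$, then $[c^x,d]\in M$. So all these commutators lie in $M\subseteq Z_z$.

If $x\notin X$, then $[c^x,d]$ has support $\{K^x\}$. By Lemma \ref{lemma: A5}(iv) there are $g,h\in N$ such that $u=[[[c^x,d],g],h]$ has order $2$ in $N/K^x$. The support of $u$ is again $\{K^x\}$. By Lemmas \ref{lemma: coordinates}(iii) and \ref{lemma: A5}(i), the element $u$ is not a square in $\Gamma/M$. So $u\notin Z_z$. Thus $X=X_t$ for $t=(c,d,z)$.
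\end{proof}

\begin{cor} \label{cor: continuity}
An abstract isomorphism $j\colon\Gamma\to\Gamma'$ from a wreathed profinite group to a profinite group is a homeomorphism.
\end{cor}
\begin{proof}
The image of a clopen set $X_t$ is the closed set $X_{j(t)}$. Every closed subset of $\Gamma$ is an intersection of clopen sets, so $j^{-1}$ is continuous. A continuous bijection between profinite groups is a homeomorphism.
\end{proof}

Because the sets $X_t$ are closed in every profinite group, first-order logic can also verify that formula (\ref{eqn: formula}) does what it should.

\begin{prop} \label{prop: sentence}
There is a first-order sentence $\sigma$ such that a profinite group satisfies $\sigma$ if and only if it is wreathed.
\end{prop}
\begin{proof}
Call a subset of a profinite group $\Gamma$ \emph{regular} if both it and its complement are of the form $X_t$. Regular sets are clopen, and quantifiers over regular sets can be replaced by quantifiers over triples. Let $\sigma$ be the conjunction of the following statements:
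\begin{itemize}
\item The group is non-trivial, and for any two distinct elements there is a regular set that contains exactly one of them.
\item The intersection of two regular sets is regular.
\item For every regular set $N$ that is a normal subgroup there is a regular set $K$ that is a subgroup with normalizer $N$ and $N/K\simeq A_5$.
\end{itemize}
If $\Gamma$ is wreathed, the regular sets are the clopen sets by Theorem \ref{theo: clopen}, and so $\sigma$ holds. Conversely, assume that $\sigma$ holds. By the first two statements the regular sets form a Boolean algebra of clopen sets that separates points. By compactness this algebra is $\B(\Gamma)$. The third statement then says that $\Gamma$ is wreathed.
\end{proof}

\section{Second-order logic in wreathed groups}

By Theorem \ref{theo: clopen}, first-order formulas can quantify over the clopen subsets of a wreathed group. The aim of this section is to show that they can also quantify over all relations between clopen subsets (Theorem \ref{theo: interpretation}).

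\subsection{Marking coordinate subgroups}

\begin{defi}
An element $x$ of a profinite group $\Gamma$ \emph{marks} a coordinate subgroup $K$ if $\overline{\langle x\rangle}\cap N_\Gamma(K)\subseteq K$. We denote by $T(x,y)$ the set of coordinate subgroups marked by both $x$ and $y$.
\end{defi}

If $n$ is the order of $x$ modulo $N_\Gamma(K)$, then $x$ marks $K$ if and only if $x^n\in K$. This condition only depends on $x$ modulo the core of $K$.

\begin{lemma} \label{lemma: marking}
Let $\Gamma$ be a profinite group, let $p\in\{2,3\}$ and let $T$ be a set of pairwise non-conjugate coordinate subgroups of $\Gamma$. Then there is a $p$-element $x\in\Gamma$ that marks exactly the coordinate subgroups $K^{x^i}$ with $K\in T$ and $i\in\mathbb{Z}$.
\end{lemma}
\begin{proof}
For a conjugacy class $\cl$ of coordinate subgroups, let $C_\cl$ be the set of all $p$-elements $x$ such that the members of $\cl$ marked by $x$ are exactly the $K^{x^i}$ with $K\in T\cap\cl$. The latter condition only depends on $x$ modulo the core of $\cl$, so $C_\cl$ is closed. By compactness it suffices to show that $C_{\cl_1}\cap\ldots\cap C_{\cl_r}\neq\emptyset$ for distinct classes $\cl_1,\ldots,\cl_r$.

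We use induction on $r$ and number the classes as in Lemma \ref{lemma: independence}. Let $L$ be as in that lemma and write $\cl,N,M$ for $\cl_r,N_r,M_r$. Let $x$ be a $p$-element that lies in $C_{\cl_i}$ for all $i<r$. (For $r=1$ take $x=1$.) The order $n$ of $x$ modulo $N$ is a power of $p$, and all orbits of $\langle x\rangle$ on $\cl$ have length $n$. Choose representatives $K_1,\ldots,K_m$ of these orbits such that $T\cap\cl\subseteq\{K_1,\ldots,K_m\}$.

Let $f\in N$ have support in $\{K_1,\ldots,K_m\}$. Then
\[
(xf)^n=x^nf^{x^{n-1}}\cdots f^{x}f.
\]
For $0<i<n$ the support of $f^{x^i}$ contains none of the representatives. So $(xf)^n\equiv x^nf$ modulo $K_j$ for every $j$. By Lemma \ref{lemma: coordinates}(i) we can choose $f$ such that $(xf)^n$ is trivial in $N/K_j$ if $K_j\in T$ and has order $p$ in $N/K_j$ otherwise.

The element $xf$ commutes with $(xf)^n$ and acts on $\cl$ in the same way as $x$. So the order of $(xf)^n$ in $N/K'$ is constant as $K'$ runs through an orbit. It follows that $xf$ marks exactly the required members of $\cl$ and that $(xf)^{np}\in M$.

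By Lemma \ref{lemma: independence} there is an $l\in L$ with $l\equiv f$ modulo $M$. We have $xl\equiv x$ modulo $L$ and $xl\equiv xf$ modulo $M$. In particular, the images of $xl$ in $\Gamma/L$ and in $\Gamma/M$ are $p$-elements. So the $p$-part of $xl$ satisfies the same two congruences, and it lies in $C_{\cl_1}\cap\ldots\cap C_{\cl_r}$.
\end{proof}

One element can only mark whole orbits. Two elements of coprime orders can mark individual subgroups.

\begin{prop} \label{prop: selection}
Let $T$ be a set of pairwise non-conjugate coordinate subgroups of a profinite group $\Gamma$. Then $T=T(x,y)$ for some $x,y\in\Gamma$.
\end{prop}
\begin{proof}
Let $x$ and $y$ be the elements provided by Lemma \ref{lemma: marking} for $p=2$ and $p=3$. Then $T\subseteq T(x,y)$. Since the members of $T$ are pairwise non-conjugate, a member of $T(x,y)$ has the form $K^{x^i}=K^{y^j}$ with $K\in T$. Then $x^i\equiv y^j$ modulo $N_\Gamma(K)$. This common image is both a $2$-element and a $3$-element, so it is trivial and $K^{x^i}=K$.
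\end{proof}

\subsection{The interpretation}

For a profinite group $\Gamma$ with $\B=\B(\Gamma)$, let $\M(\Gamma)$ be the many-sorted first-order structure with the sorts
\[
\Gamma,\quad \B,\quad \mathcal{P}(\B),\quad \mathcal{P}(\B^2),\quad \mathcal{P}(\B^3),\quad\ldots,
\]
where $\mathcal{P}$ denotes the full power set. It is equipped with the group law of $\Gamma$ and with the membership relations $x\in X$ and $(X_1,\ldots,X_n)\in R$, for $x\in\Gamma$, $X,X_i\in\B$ and $R\subseteq\B^n$.

\begin{theo} \label{theo: interpretation}
For a wreathed profinite group $\Gamma$, the structure $\M(\Gamma)$ is interpretable without parameters in the abstract group $\Gamma$. The interpretation is the identity on the sort $\Gamma$ and its formulas do not depend on $\Gamma$.
\end{theo}
\begin{proof}
By Theorem \ref{theo: clopen}, the sort $\B$ is interpreted by the triples $t$ for which the complement of $X_t$ has the form $X_{t'}$. Two triples are identified if they define the same set. Being a coordinate subgroup is a definable property of an element of $\B$. Marking is also definable, because $\overline{\langle x\rangle}$ is the intersection of all open subgroups that contain $x$.

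Fix $n\geq 1$. For a tuple $q=(x_0,y_0,\ldots,x_{2n},y_{2n})$ in $\Gamma$, let $R_q$ be the set of all $(X_1,\ldots,X_n)\in\B^n$ for which there are $K\in T(x_0,y_0)$ and $g_1,\ldots,g_{2n}\in\Gamma$ such that $K^{g_j}\in T(x_j,y_j)$ for $j=1,\ldots,2n$ and
\begin{equation} \label{eqn: decode}
X_i=\{x\in\Gamma\mid [g_{2i-1}^{\,x},g_{2i}]\in M\}\quad\text{for } i=1,\ldots,n,
\end{equation}
where $M=N_\Gamma(K)$. Membership in $R_q$ is defined by a formula that only depends on $n$. So it suffices to show that every $R\subseteq\B^n$ is of the form $R_q$.

The cardinal $\mu=|\B|$ is infinite and equals the number of open normal subgroups of $\Gamma$. Each open normal subgroup $N_0$ contains $\mu$ open normal subgroups of $\Gamma$, since the map $N\mapsto N\cap N_0$ has finite fibres.

Let $\xi=(X_1,\ldots,X_n)\in\B^n$. We say that an open normal subgroup $M$ is \emph{suitable} for $\xi$ if (\ref{eqn: decode}) holds for some $g_1,\ldots,g_{2n}\in\Gamma$. There are $\mu$ open normal subgroups $N$ such that all the $X_i$ are unions of cosets of $N$. For each of them, the core of a coordinate subgroup with normalizer $N$ is suitable by Lemma \ref{lemma: commutator code}, and it determines $N$ by Lemma \ref{lemma: coordinates}(ii). So there are $\mu$ suitable subgroups for $\xi$.

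As $|R|\leq\mu$, we can use transfinite recursion to choose pairwise distinct subgroups $M_\xi$ ($\xi\in R$) with $M_\xi$ suitable for $\xi$. Let $g_1(\xi),\ldots,g_{2n}(\xi)$ be corresponding elements, set $g_0(\xi)=1$, and let $K_\xi$ be a coordinate subgroup with normalizer $M_\xi$. Conjugate coordinate subgroups have the same normalizer, so the $K_\xi$ are pairwise non-conjugate. By Proposition \ref{prop: selection} there is a tuple $q$ such that
\[
T(x_j,y_j)=\bigl\{K_\xi^{\,g_j(\xi)}\ \big|\ \xi\in R\bigr\}\quad\text{for } j=0,\ldots,2n.
\]
Then $R\subseteq R_q$. Conversely, let $K$ and $g_1,\ldots,g_{2n}$ witness that $(X_1,\ldots,X_n)\in R_q$. Then $K=K_\xi$ for some $\xi\in R$. The only conjugate of $K_\xi$ in $T(x_j,y_j)$ is $K_\xi^{\,g_j(\xi)}$, and so $g_j\equiv g_j(\xi)$ modulo $M_\xi$. The sets in (\ref{eqn: decode}) only depend on the $g_j$ modulo $M=M_\xi$. Hence $(X_1,\ldots,X_n)=\xi\in R$.
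\end{proof}

The usual translation of formulas along an interpretation now gives:

\begin{cor} \label{cor: translation}
Every sentence about $\M(\Gamma)$ is equivalent, for all wreathed groups $\Gamma$ simultaneously, to a sentence in the language of groups. Every elementary embedding $\Gamma\to\Gamma'$ of wreathed groups extends to an elementary embedding $\M(\Gamma)\to\M(\Gamma')$. \qed
\end{cor}

\section{The theories of free profinite groups}

We now apply Corollary \ref{cor: translation} to prove the theorems stated in the introduction. Formulas about $\M(\Gamma)$ can use the whole of second-order logic on the set $\B(\Gamma)$. For example, they can say that a subset of $\B(\Gamma)$ is finite or that a relation on $\B(\Gamma)$ is a well-order.

\subsection{Axiomatizing freeness}

\begin{theo} \label{theo: axiom}
For every second-order sentence $\varphi$ in the language of equality there is a first-order sentence $\varphi^*$ in the language of groups such that a profinite group satisfies $\varphi^*$ if and only if it is free of some rank $\kappa\geq2$ that satisfies $\varphi$.
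\end{theo}
\begin{proof}
Let $\Gamma$ be wreathed and $\B=\B(\Gamma)$. For $\mathcal{A}\subseteq\B$ let $X(\mathcal{A})$ be the set of all non-trivial elements of $\Gamma$ that lie in every member of $\mathcal{A}$. Consider the following conditions on two subsets $\mathcal{A}$ and $\mathcal{I}$ of $\B$, where $X=X(\mathcal{A})$.
\begin{itemize}
\item[(a)] Every $U\in\mathcal{I}$ contains exactly one element $x_U$ of $X$, and $U\mapsto x_U$ is a bijection from $\mathcal{I}$ to $X$.
\item[(b)] For every open normal subgroup $N$, the set $\{U\in\mathcal{I}\mid x_U\notin N\}$ is finite.
\item[(c)] No proper open subgroup contains $X$.
\item[(d)] Let $G$ be a finite subset of $\B$ equipped with a group law, and let $\alpha\colon\mathcal{I}\to G$ be a map that sends all but finitely many elements to the identity. Then there is a map $G\to\B$, $g\mapsto Y_g$, such that $\Gamma$ is the disjoint union of the $Y_g$, we have $Y_gY_h\subseteq Y_{gh}$ for all $g,h\in G$, and $x_U\in Y_{\alpha(U)}$ for all $U\in\mathcal{I}$.
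\end{itemize}
These conditions only quantify over elements of $\Gamma$, elements of $\B$ and relations on $\B$. So their conjunction is a formula $\beta(\mathcal{A},\mathcal{I})$ about $\M(\Gamma)$.

The $Y_g$ in (d) are the fibres of a continuous homomorphism $\Gamma\to G$. Since $\B$ is infinite, every finite group is isomorphic to one of the groups $G$ in (d). So $\beta(\mathcal{A},\mathcal{I})$ implies that $X(\mathcal{A})$ is a basis of cardinality $|\mathcal{I}|$. Conversely, let $X$ be a basis. The closed set $X\cup\{1\}$ is an intersection of clopen sets, so $X=X(\mathcal{A})$ for some $\mathcal{A}$. As $X$ is discrete, we can choose for every $x\in X$ a clopen set that meets $X$ exactly in $x$. These sets form an $\mathcal{I}$ for which $\beta(\mathcal{A},\mathcal{I})$ holds.

Let $\varphi^{\mathcal{I}}$ be obtained from $\varphi$ by restricting all quantifiers to elements of $\mathcal{I}$ and relations on $\mathcal{I}$. We define $\varphi^*$ as the conjunction of the sentence $\sigma$ from Proposition \ref{prop: sentence} with the translation (Corollary \ref{cor: translation}) of
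\[
\exists\mathcal{A}\,\exists\mathcal{I}\ \bigl(\beta(\mathcal{A},\mathcal{I})\wedge\varphi^{\mathcal{I}}\bigr).
\]
A profinite group satisfies $\varphi^*$ if and only if it is wreathed and has a basis whose cardinality satisfies $\varphi$. By Proposition \ref{prop: free is wreathed}, and because wreathed groups are non-abelian, $\F_\kappa$ is wreathed exactly when $\kappa\geq 2$.
\end{proof}

\begin{cor} \label{cor: Galois}
The absolute Galois groups of $\mathbb{C}(t)$ and $\overline{\mathbb{Q}}(t)$ are not elementarily equivalent. There is a first-order sentence that holds in the absolute Galois group of $\mathbb{C}(t)$ if and only if the continuum hypothesis is true.
\end{cor}
\begin{proof}
By \cite{Douady} these groups are free of rank $2^{\aleph_0}$ and $\aleph_0$ respectively. Apply Theorem \ref{theo: axiom} to second-order sentences that characterize $\aleph_0$ and $\aleph_1$.
\end{proof}

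In the same way, Shafarevich's conjecture is equivalent to the truth of one first-order sentence in the abstract group $\operatorname{Gal}(\overline{\mathbb{Q}}/\mathbb{Q}^{\mathrm{ab}})$.

\subsection{Classification up to elementary equivalence} \label{subsec: classification}

To translate in the opposite direction we need an explicit description of the free profinite group $\F(I)$ with basis $I$. Let $H(I)$ be the set of all pairs $(n,\alpha)$, where $n\geq 1$ and $\alpha$ is a map from a finite subset of $I$ to the symmetric group $S_n$. We extend $\alpha$ by $1$ to the rest of $I$. The resulting homomorphisms $\F(I)\to S_n$ separate points. So they identify $\F(I)$ with the closure of the image of the abstract free group in $\prod_{(n,\alpha)\in H(I)}S_n$. In other words:
\begin{itemize}
\item[($*$)] $\F(I)$ is the group, under pointwise multiplication, of all functions $\xi$ on $H(I)$ such that for every finite $H_0\subseteq H(I)$ there is a group word $w$ in $I$ with $\xi(n,\alpha)=\alpha(w)$ for all $(n,\alpha)\in H_0$.
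\end{itemize}

\begin{lemma} \label{lemma: converse translation}
For every sentence $\psi$ in the language of groups there is a second-order sentence $\psi'$ in the language of equality such that an infinite cardinal $\kappa$ satisfies $\psi'$ if and only if $\F_\kappa$ satisfies $\psi$.
\end{lemma}
\begin{proof}
Regard the elements of an infinite set $I$ as atoms and let $\HF(I)$ consist of these atoms and the hereditarily finite sets built from them. Then $|\HF(I)|=|I|$. The elements of $H(I)$, the finite subsets of $H(I)$, the group words in $I$ and the elements of the groups $S_n$ all belong to $\HF(I)$, and the evaluation of words is first-order definable in $(\HF(I),\in,I)$. A function $\xi$ as in ($*$) is a binary relation on $\HF(I)$. So ($*$) turns $\psi$ into a second-order sentence $\psi_1$, independent of $I$, that holds in $(\HF(I),\in,I)$ if and only if $\psi$ holds in $\F(I)$.

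Let $A$ be a set with a binary relation $E$ and a subset $I$. Then $(A,E,I)$ is isomorphic to $(\HF(I),\in,I)$ if and only if $E$ is well-founded, the elements of $I$ have no $E$-predecessors, and sending an element to its set of $E$-predecessors is a bijection from $A\smallsetminus I$ to the set of finite subsets of $A$. These are second-order conditions. We let $\psi'$ say about $A$ that there are such $E$ and $I$ for which $|I|=|A|$ and $\psi_1$ holds.
\end{proof}

\begin{theo} \label{theo: equivalence}
Let $\kappa\geq 2$ be a cardinal. A profinite group is elementarily equivalent to $\F_\kappa$ if and only if it is isomorphic to $\F_\lambda$ for some $\lambda\equiv_2\kappa$. In particular, $\F_\kappa$ and $\F_\lambda$ are elementarily equivalent if and only if $\kappa\equiv_2\lambda$.
\end{theo}
\begin{proof}
Assume that $\Gamma$ is elementarily equivalent to $\F_\kappa$. By Theorem \ref{theo: axiom}, the group $\Gamma$ satisfies $\varphi^*$ for every second-order sentence $\varphi$ that holds in $\kappa$. So $\Gamma$ is free and its rank $\lambda$ satisfies all these sentences, i.e., $\lambda\equiv_2\kappa$.

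Conversely, let $\lambda\equiv_2\kappa$. If $\kappa$ is finite, then $\lambda=\kappa$. Otherwise both cardinals are infinite and the claim follows from Lemma \ref{lemma: converse translation}.
\end{proof}

\subsection{Elementary embeddings and large cardinals}

The connection between second-order logic and extendible cardinals goes back to Magidor \cite{Magidor}, and the set-theoretic part of the next proof follows the standard pattern. We use two classical facts (\cite[\S\S 1--2]{Kanamori}). An uncountable cardinal $\delta$ that carries a non-principal $\delta$-complete ultrafilter is strongly inaccessible. By Zermelo's theorem, the models of second-order Zermelo--Fraenkel set theory are, up to isomorphism, the structures $(V_\theta,\in)$ with $\theta$ strongly inaccessible. For such $\theta$ we have $|V_\theta|=\theta$.

\begin{theo} \label{theo: embeddings}
Let $\kappa\geq 2$.
\begin{enumerate}
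\item Every continuous elementary embedding of $\F_\kappa$ into a profinite group is surjective.
\item If $\F_\kappa$ has a non-surjective elementary embedding into a profinite group, then there is a $1$-extendible cardinal $\delta\leq\kappa$.
\item If $\kappa$ is $1$-extendible, then $\F_\kappa$ has a non-surjective elementary embedding into $\F_\lambda$ for some $\lambda>\kappa$.
\end{enumerate}
\end{theo}
\begin{proof}
For (i) and (ii), let $j$ be an elementary embedding of $\Gamma=\F_\kappa$ into a profinite group $\Gamma'$. Both groups are wreathed by Propositions \ref{prop: free is wreathed} and \ref{prop: sentence}. So $j$ extends to an elementary embedding $j\colon\M(\Gamma)\to\M(\Gamma')$. We write $\B=\B(\Gamma)$ and $\B'=\B(\Gamma')$. We use $j[S]$ for the pointwise image of a set $S$, as opposed to the value $j(S)$ when $S$ is itself an element of $\M(\Gamma)$.

Let us prove (i). Choose $\mathcal{A}$ and $\mathcal{I}$ that satisfy the formula $\beta$ from the proof of Theorem \ref{theo: axiom}. Then $X=X(\mathcal{A})$ is a basis of $\Gamma$, the set $X'=X(j(\mathcal{A}))$ is a basis of $\Gamma'$, and $j[X]\subseteq X'$. For $x\in X$ let $U_x$ be the open subgroup of index $2$ that contains $X\smallsetminus\{x\}$ but not $x$. Define $U_{x'}\leq\Gamma'$ for $x'\in X'$ in the same way. A product of distinct elements $x_1,\ldots,x_r$ of $X$ lies in none of $U_{x_1},\ldots,U_{x_r}$. So by compactness there is a $g\in\Gamma$ that lies in no $U_x$. By elementarity $j(g)$ lies in no $U_{x'}$.

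If $j$ is continuous, $j[\Gamma]$ is the closed subgroup generated by $j[X]$. An element $x'\in X'\smallsetminus j[X]$ would therefore give $j(g)\in j[\Gamma]\subseteq U_{x'}$. Thus $j[X]=X'$ and $j[\Gamma]=\Gamma'$.

Next we prove (ii). Suppose first that $j[\B]=\B'$. For $y\in\Gamma'$, the set $\{X\in\B\mid y\in j(X)\}$ is an ultrafilter of $\B$, so its members have a common point $x$. Then $j(x)$ lies in every clopen set that contains $y$, whence $j(x)=y$. So if $j\colon\Gamma\to\Gamma'$ is not surjective, then $j[\B]\neq\B'$.

Choose a well-order $<$ of $\B$ of type $\mu=|\B|=\max(\kappa,\aleph_0)$. Then $j(<)$ is a well-order of $\B'$, say of type $\mu'$. We identify $\B$ with $\mu$ and $\B'$ with $\mu'$, so that $j\colon\mu\to\mu'$ is strictly increasing. Let $\delta<\mu'$ be the least ordinal outside its image. Then $\delta\leq\mu$ and $j(\gamma)=\gamma$ for all $\gamma<\delta$. The initial segment $\delta$ of $\mu$, as an element of $\mathcal{P}(\B)$, is sent by $j$ to an initial segment $\delta'$ of $\mu'$. We have $\delta'=\mu'$ if $\delta=\mu$, and otherwise $\delta'$ is the image of the ordinal $\delta$ under $j\colon\mu\to\mu'$. In both cases $\delta'>\delta$. By restricting quantifiers we see that $j$ preserves all second-order statements about $\delta$, with elements of $\delta$ and relations on $\delta$ as parameters, when $\delta$ is replaced by $\delta'$.

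Each ordinal $\leq\omega$ is characterized, as an ordered set, by a second-order sentence. So $\delta>\omega$. The set
\[
\mathcal{U}=\{S\subseteq\delta\mid\delta\in j(S)\}
\]
is a non-principal ultrafilter on $\delta$. Let $\gamma<\delta$ and let $(S_\alpha)_{\alpha<\gamma}$ be a family in $\mathcal{U}$, regarded as a binary relation on $\delta$. Since $j$ fixes $\gamma$ and all smaller ordinals, it sends this family to $(j(S_\alpha))_{\alpha<\gamma}$. Thus $\delta\in\bigcap j(S_\alpha)=j(\bigcap S_\alpha)$, and $\mathcal{U}$ is $\delta$-complete. In particular, $\delta$ is not a union of $\gamma$ singletons for any $\gamma<\delta$. So $\delta$ is an uncountable cardinal, $\delta\leq\kappa$, and $\delta$ is strongly inaccessible. By elementarity $\delta'$ is also a cardinal.

Choose a binary relation $E$ on $\delta$ with $(\delta,E)\simeq(V_\delta,\in)$, and let $f$ be the isomorphism from $(\delta,<)$ onto the ordinals of $(\delta,E)$. By Zermelo's theorem, $(\delta',j(E))\simeq(V_{\delta'},\in)$. The elements of $V_{\delta+1}$ are the subsets of $V_\delta$, so first-order statements about $V_{\delta+1}$ are second-order statements about $V_\delta$. Hence $j$ induces an elementary embedding $V_{\delta+1}\to V_{\delta'+1}$. It sends the largest ordinal $\delta$ to $\delta'$. It fixes all smaller ordinals, because $j(f(\gamma))=j(f)(\gamma)$ for $\gamma<\delta$ and $j(f)$ enumerates the ordinals of $(\delta',j(E))$. Thus $\delta$ is $1$-extendible.

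Finally, for (iii), let $e\colon V_{\kappa+1}\to V_\zeta$ be an elementary embedding with critical point $\kappa$. By elementarity $\zeta=\lambda+1$, where $\lambda=e(\kappa)$ is a cardinal greater than $\kappa$. For an infinite cardinal $\theta$ and $I=\theta$, the functions $\xi$ in ($*$) are subsets of $V_\theta$. So ($*$) defines the group $\F_\theta$ in $(V_{\theta+1},\in)$, by formulas that have no parameters and do not depend on $\theta$. Therefore $e$ restricts to an elementary embedding $\F_\kappa\to\F_\lambda$. By Corollary \ref{cor: continuity} it is not surjective, since the two groups have different ranks.
\end{proof}

We close with two examples. The first shows that Theorem \ref{theo: JL} does not extend to all free profinite groups. The second shows that rank one has to be excluded in Theorem \ref{theo: axiom}.

\begin{ex} \label{ex: equivalent}
There are at most $2^{\aleph_0}$ complete second-order theories in the language of equality. So there are ordinals $\alpha<\beta<(2^{\aleph_0})^+$ with $\aleph_\alpha\equiv_2\aleph_\beta$. The groups $\F_{\aleph_\alpha}$ and $\F_{\aleph_\beta}$ are elementarily equivalent by Theorem \ref{theo: equivalence}. By Corollary \ref{cor: continuity} they are not isomorphic, even as abstract groups.
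\end{ex}

\begin{ex}
No sentence characterizes $\F_1=\widehat{\mathbb{Z}}$ among profinite groups. Indeed, a non-principal ultraproduct of the groups $\mathbb{Z}_p$, taken over the primes $p$, is torsion-free and divisible. Adding such a direct summand does not change the Szmielew invariants of an abelian group of unbounded exponent, and hence does not change its theory (\cite{Szmielew}). So the corresponding ultraproduct of the groups $\widehat{\mathbb{Z}}\times\mathbb{Z}_p$ is elementarily equivalent to $\widehat{\mathbb{Z}}$. Every sentence that holds in $\widehat{\mathbb{Z}}$ therefore holds in $\widehat{\mathbb{Z}}\times\mathbb{Z}_p$ for some $p$.
\end{ex}

\end{document}
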